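\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{extended}[equation]{Extension of Main Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{weakfactor}{Weak Factorization Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\mathcal U}
\newcommand{\Hol}{\mathcal H}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Car}{\mathrm{Car}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{The Sharp Lower Bound for Multiparameter Riesz Commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

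\begin{abstract}
Let $b$ be a function on $\R^{d_1}\times\cdots\times\R^{d_t}$ with at most $N$ scales in each parameter. We show that its Chang--Fefferman BMO norm is at most a constant times $(\log N)^{\lfloor t/2\rfloor/\max\{p,p'\}}$ times the $L^p$ norm of any one of its iterated Riesz commutators. This order is attained for every $t$, all dimensions and all $1<p<\infty$. The result replaces the lower bound stated by Lacey, Petermichl, Pipher and Wick, which was recently disproved for Hilbert transforms on $L^2$. The main tool is a covering lemma for rectangles.
\end{abstract}

\maketitle

\section{Introduction}

Coifman, Rochberg and Weiss \cite{CRW} characterized BMO by the commutators of Riesz transforms. The analogous statement for iterated commutators and Chang--Fefferman BMO was asserted for Hilbert transforms in \cite{FL,LT}, and for Riesz transforms by Lacey, Petermichl, Pipher and Wick \cite{LPPW}. The upper bound holds. However, Holmes, Treil and Volberg \cite{HTV} showed that a step in the proof of the lower bound for Hilbert transforms is false. The bound itself has now been disproved, for Hilbert transforms on $L^2$, by Limani, Perfekt and Rydhe \cite{LPR}, by Ma, Lu and Zu \cite{MLZ}, and by Domelevo, Petermichl and Volberg \cite{DPV1,DPV2}. Here we find the inequality that holds in its place, with the exact order of its constant, throughout the range considered in \cite{LPPW}.

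Let $\R^{\vec d}=\R^{d_1}\times\cdots\times\R^{d_t}$, let $\mathrm R_{s,j}$ be the $j$th Riesz transform in the $s$th factor, and let $\mathrm M_b$ denote multiplication by $b$. For $\vec\jmath=(j_1,\dots,j_t)$ put
\[
\mathrm C_{\vec\jmath}(b,f)=[\cdots[[\mathrm M_b,\mathrm R_{1,j_1}],\mathrm R_{2,j_2}],\cdots,\mathrm R_{t,j_t}]f .
\]
A function \emph{has $N$ scales} if, in each parameter, at most $N$ different side lengths occur in its Meyer wavelet expansion. These lengths need not be consecutive. A function whose spectrum lies in
\begin{equation}\label{e.band}
\{\xi: 1\le|\xi_s|\le 2^N,\ 1\le s\le t\}
\end{equation}
has $N+O(1)$ scales. Throughout,
\[
1<p<\infty,\qquad q=\max\{p,p'\},\qquad m=\lfloor t/2\rfloor,\qquad N\ge2,
\]
and implied constants may depend on $p$ and $\vec d$, but never on $N$.

\begin{maintheorem}
If the Schwartz function $b$ has $N$ scales, then for each $\vec\jmath$,
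\begin{equation}\label{e.main}
(\log N)^{-m/q}\norm b_{\BMO}\lesssim\norm{\mathrm C_{\vec\jmath}(b,\cdot)}_{p\to p}\lesssim\norm b_{\BMO}.
\end{equation}
For every large $N$ there is a Schwartz function $b\ne0$, independent of $p$ and with spectrum in \eqref{e.band}, such that
\begin{equation}\label{e.sharp}
\max_{\vec\jmath}\,\norm{\mathrm C_{\vec\jmath}(b,\cdot)}_{p\to p}\lesssim(\log N)^{-m/q}\norm b_{\BMO}.
\end{equation}
\end{maintheorem}

The right inequality in \eqref{e.main} is the upper bound of \cite[\S5]{LPPW}. We prove the left inequality and \eqref{e.sharp}. In particular, the equivalence stated in \cite{LPPW} fails for every $t\ge2$, every $\vec d$ and every $p$. The loss is largest at $p=2$, and its exponent tends to zero as $p$ tends to $1$ or $\infty$. The same result holds for all nonconstant smooth homogeneous multipliers, including cone multipliers; see Theorem~\ref{t.extended}.

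There is a dual formulation. Define the bilinear map $\Pi_{\vec\jmath}$ by $\int\mathrm C_{\vec\jmath}(b,u)\,v=\int b\,\Pi_{\vec\jmath}(u,v)$. Let $L^p\widehat\odot L^{p'}$ be the space of sums $\sum_{\vec\jmath,k}\Pi_{\vec\jmath}(u_{\vec\jmath,k},v_{\vec\jmath,k})$, normed by the infimum of $\sum\norm{u_{\vec\jmath,k}}_p\norm{v_{\vec\jmath,k}}_{p'}$. By the upper bound, it embeds in the product Hardy space $H^1=H^1(\R^{\vec d})$.

\begin{weakfactor}
Fix $\vec\jmath$. Every $f\in H^1$ with $N$ scales can be written as
\[
f=\sum_k\Pi_{\vec\jmath}(u_k,v_k),\qquad \sum_k\norm{u_k}_p\norm{v_k}_{p'}\lesssim(\log N)^{m/q}\norm f_{H^1}.
\]
The order $(\log N)^{m/q}$ is optimal, even if all $\vec\jmath$ may be used. Hence $L^p\widehat\odot L^{p'}\ne H^1$ whenever $t\ge2$.
\end{weakfactor}

In the lower bound the commutator is used only to control the $L^q$ oscillation of $b$ on single rectangles. Estimates of that kind are known for bi-commutators \cite{AHLMO,LL}, and we obtain ours by Janson's device \cite{Jan} of expanding the reciprocal of the kernel. Rectangles do not control open sets, by Carleson's example \cite{Car}, and our main task is to measure the discrepancy.

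For $q=2$ this is a moment computation. For $q>2$ it is not enough to find a rectangle that contains a large share of the wavelet coefficients. Those coefficients must also pile up to their full height inside the rectangle. We arrange this with Lemma~\ref{l.cover}, which enlarges rectangles, at bounded cost in measure, until a typical one contains a typical neighbor. It is related in spirit to the lemmas of Journ\'e \cite{Jou} and Pipher \cite{Pip}.

The example behind \eqref{e.sharp} is built from a tree with two opposite orders and a diagonal strip at each vertex. That construction and its $L^2$ theory come from \cite{LPR,MLZ,DPV1,DPV2}. We add the sharp $L^p$ estimates and the passage to higher dimensions.

Section~\ref{s.bmo} collects facts about product BMO. Section~\ref{s.rect} compares rectangles with open sets. The lower bound is proved in \S\ref{s.lower}, and its sharpness in \S\ref{s.sharp}.

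\section{Wavelets and Chang--Fefferman BMO}\label{s.bmo}

A \emph{dyadic rectangle} is a product $R=R_1\times\cdots\times R_t$ of dyadic cubes $R_s\subset\R^{d_s}$. For $A\subset\{1,\dots,t\}$ we write $R_A=\prod_{s\in A}R_s$. The maximal function $\mathrm M$ over dyadic rectangles is bounded on $L^r$ for $r>1$. The union of a family $\U$ of rectangles is denoted by $\sh\U$.

Given numbers $\mu_R\ge0$ indexed by the dyadic rectangles, set
\begin{gather*}
Y=\sum_R\mu_R\one_R,\qquad Y_S=\sum_{R\subset S}\mu_R\one_R,\\
\norm\mu_{\rec}=\sup_S\frac1{|S|}\int Y_S,\qquad
\norm\mu_{\Car}=\sup_{\U}\frac1{|\sh\U|}\sum_{R\in\U}\mu_R|R| .
\end{gather*}
Here $S$ runs over dyadic rectangles and $\U$ over finite families of them. We say that $\mu$ has $N$ scales if, for each $s$, the cubes $R_s$ with $\mu_R\ne0$ have at most $N$ side lengths.

Let $\{w_R^\varepsilon\}$ be the tensor product Meyer basis. Its elements are real and orthonormal. The $s$th factor of $w_R^\varepsilon$ is a Schwartz function adapted to $R_s$, with spectrum in an annulus $|\xi_s|\simeq1/\ell(R_s)$. To a function $f$ we attach $\mu_R(f)=|R|^{-1}\sum_\varepsilon|\langle f,w_R^\varepsilon\rangle|^2$ and the corresponding function $Y(f)$. We use the following standard facts; see \cite{CF1} and \cite[\S\S2--3]{LPPW}.
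\begin{gather*}
\norm f_r\simeq\norm{Y(f)^{1/2}}_r\quad(1<r<\infty),\qquad \norm f_{H^1}\simeq\norm{Y(f)^{1/2}}_1,\\
\norm b_{\BMO}^2=\norm{\mu(b)}_{\Car},\qquad \Bigl|\int bf\Bigr|\lesssim\norm b_{\BMO}\norm f_{H^1}.
\end{gather*}
If $0<\norm b_{\BMO}<\infty$, there is a finite combination $f\neq0$ of wavelets occurring in $b$ such that
\begin{equation}\label{e.norming}
\int bf\gtrsim\norm b_{\BMO}\norm f_{H^1}.
\end{equation}
Indeed, take a nearly extremal family $\U$ and let $f$ be the conjugate of the part of $b$ indexed by $\U$. Then $\int bf=\norm f_2^2$, while $\norm f_2\gtrsim\norm b_{\BMO}|\sh\U|^{1/2}$ and $\norm f_{H^1}\lesssim|\sh\U|^{1/2}\norm f_2$.

Two more standard lemmas will be needed.

\begin{lemma}\label{l.carleson}
Let $\lambda=\norm\mu_{\Car}$, $\gamma_R\ge0$ and $1<r<\infty$. Then
\begin{align}
\sum_R\mu_R|R|\gamma_R&\le\lambda\int\sup_R\gamma_R\one_R,\label{e.car1}\\
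\int\Bigl(\sum_R\mu_R\gamma_R\one_R\Bigr)^r&\lesssim\lambda^{r-1}\sum_R\mu_R|R|\gamma_R^r.\label{e.car2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that the sums are finite. For \eqref{e.car1}, apply the definition of $\lambda$ to $\{R:\gamma_R>\tau\}$ and integrate in $\tau$. Let $F=\sum\mu_R\gamma_R\one_R$. By H\"older's inequality and \eqref{e.car1},
\[
\int F^r=\sum_R\mu_R\gamma_R\int_RF^{r-1}\le\Bigl(\sum_R\mu_R|R|\gamma_R^r\Bigr)^{1/r}\Bigl(\lambda\int(\mathrm MF^{r-1})^{r'}\Bigr)^{1/r'} .
\]
The maximal theorem now gives \eqref{e.car2}.
\end{proof}

Taking $\gamma_R=1$ and $r=2$, we obtain
\begin{equation}\label{e.L4}
\norm b_4^4\lesssim\norm b_{\BMO}^2\norm b_2^2 .
\end{equation}

\begin{lemma}[Chang and Fefferman \cite{CF2}]\label{l.CZ}
Let $1<r<2$, $f\in L^r$ and $\tau>0$. Then $f=f'+f''$, where $\norm{f'}_2^2\lesssim\tau^{2-r}\norm f_r^r$ and $\norm{f''}_{H^1}\lesssim\tau^{1-r}\norm f_r^r$.
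\end{lemma}

\begin{proof}
Let $\Omega=\{Y(f)>\tau^2\}$, and let $f''$ consist of the wavelet terms with $|R\cap\Omega|>|R|/2$. Then $\norm{f'}_2^2\le2\int_{\Omega^c}Y(f)$, which gives the first bound. The function $Y(f'')\le Y(f)$ is supported in $\{\mathrm M\one_\Omega>1/2\}$, a set of measure $\lesssim\tau^{-r}\norm f_r^r$. H\"older's inequality gives the second bound.
\end{proof}

\section{Rectangles and Open Sets}\label{s.rect}

This section contains the main part of the lower bound.

\begin{theorem}\label{t.dyadic}
If $\mu$ has $N$ scales and $1\le r<\infty$, then
\[
\norm\mu_{\Car}^r\lesssim(\log N)^m\,\sup_S\frac1{|S|}\int Y_S^{\,r}.
\]
\end{theorem}

The point is that the power of $\log N$ does not depend on $r$. Restricting $\mu$ to a subfamily only decreases $Y_S$. So we may assume that $\mu$ is positive on a finite family $\U$ and zero elsewhere, and it suffices to estimate
\[
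\lambda=\frac1{|\sh\U|}\int Y .
\]
Call a cube in $\R^{d_s}$ \emph{allowed} if it is dyadic and has the side length of some $R_s$ with $R\in\U$. A product of allowed cubes is also called allowed.

\subsection{The Case $r=1$}

Normalize so that $\norm\mu_{\rec}=1$, and put $\kappa=1+\log N$. We begin with a form of the Garsia--Neveu inequality \cite{Gar} in one parameter. For finitely many $\beta_I\ge0$ indexed by allowed cubes,
\begin{equation}\label{e.garsia}
\int\Bigl(\sum_I\beta_I\one_I\Bigr)^\kappa\le\kappa^\kappa\sum_{I\text{ allowed}}|I|\Bigl(\frac1{|I|}\sum_{I'\subset I}\beta_{I'}|I'|\Bigr)^\kappa .
\end{equation}
To see this, list the allowed lengths in decreasing order, and let $a_i$ be the part of the sum with the $i$th length. Put $A_i=a_1+\dots+a_i$, $A_0=0$ and $F=\sum_ia_i$. Let $Z_i$ be the conditional expectation of $\sum_{j\ge i}a_j$ with respect to the cubes of the $i$th length. By convexity,
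\[
F^\kappa\le\kappa\sum_jA_j^{\kappa-1}a_j=\kappa\sum_i\bigl(A_i^{\kappa-1}-A_{i-1}^{\kappa-1}\bigr)\sum_{j\ge i}a_j .
\]
Hence $\int F^\kappa\le\kappa\int F^{\kappa-1}\max_iZ_i$. H\"older's inequality gives $\int F^\kappa\le\kappa^\kappa\sum_i\int Z_i^\kappa$, which is \eqref{e.garsia}.

If two dyadic rectangles meet, their sides are nested in every coordinate. So one of them has the smaller side, or an equal one, in at least $t-m$ coordinates. Therefore
\[
\int Y^2\le2\sum_{\#A=t-m}\Sigma_A,\qquad \Sigma_A=\sum_{R,R':\ R'_A\subset R_A}\mu_R\mu_{R'}|R\cap R'| .
\]
Fix $A$ and let $B$ be its complement, so that $\#B=m$. For an allowed rectangle $Q$ in the variables of $A$, define a function of the variables of $B$ by
\[
G_Q=\frac1{|Q|}\sum_{R':\ R'_A\subset Q}\mu_{R'}|R'_A|\,\one_{R'_B}.
\]
Apply \eqref{e.garsia} in each variable of $B$ in turn, and then use $\int Y_S\le|S|$. This gives
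\[
\sum_Q|Q|\int G_Q^\kappa\le\kappa^{m\kappa}\sum_{S\text{ allowed}}|S|\Bigl(\frac1{|S|}\int Y_S\Bigr)^\kappa\le\kappa^{m\kappa}N^t\int Y,
\]
because a rectangle lies in at most $N^t$ allowed rectangles. Since every $\mu_R\le1$, we also have $\sum_{R:\,R_A=Q}\mu_R\one_{R_B}\le N^m$. By H\"older's inequality,
\begin{align*}
\Sigma_A=\sum_R\mu_R|R_A|\int_{R_B}G_{R_A}
&\le\Bigl(\int Y\Bigr)^{1-1/\kappa}\Bigl(N^m\sum_Q|Q|\int G_Q^\kappa\Bigr)^{1/\kappa}\\
&\le e^{t+m}\kappa^m\int Y .
\end{align*}
As $\int Y^2\ge\lambda\int Y$, we conclude that $\lambda\lesssim(\log N)^m$.

\subsection{A Covering Lemma}

Choose a point $z$ at random, with density $Y/\int Y$. Then choose $R$ and $R'$ independently among the rectangles of $\U$ that contain $z$, each rectangle having probability $\mu_R/Y(z)$. The law of $(R,R')$ is symmetric. The pair $(R,z)$ has density $\mu_R\one_R(z)/\int Y$, so that $z$ is uniformly distributed in $R$ when $R$ is given.

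\begin{lemma}\label{l.cover}
Let $0<\delta<1$. There are a set $V$ and a map $R\mapsto R^*\supset R$ from $\U$ to the allowed rectangles such that
\[
|V|\le C_{\delta,t}|\sh\U|,\qquad\Prob(R^*\not\subset V)\le\delta,\qquad\Prob(R'\not\subset R^*)\le\delta .
\]
The constant $C_{\delta,t}$ does not depend on $\mu$ or on the number of scales.
\end{lemma}

\begin{proof}
Let $\eta_1,\dots,\eta_t\in(0,1)$ be constants, to be chosen at the end. We enlarge each side separately and repeatedly. Put $Q_s^0(R)=R_s$. Once $Q_s^j$ is defined on $\U$, let $Q_s^{j+1}(R)$ be the largest dyadic cube $Q\supset R_s$ such that
\[
\Prob\bigl(Q_s^j(R')\supset Q\bigm|R\bigr)\ge\eta_s .
\]
If there is no such cube, put $Q_s^{j+1}(R)=R_s$. By maximality, $Q_s^{j+1}(R)$ is either $R_s$ or one of the cubes $Q_s^j(R')$, so all these cubes are allowed.

The cubes $Q_s^j(R')$ and $Q_s^{j+1}(R)$ both contain $z_s$. If the first is not contained in the second, then it contains the parent of the second. Hence
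\begin{equation}\label{e.quantile}
\Prob\bigl(Q_s^j(R')\not\subset Q_s^{j+1}(R)\bigr)\le\eta_s .
\end{equation}

For a vector $a$ of nonnegative integers let $R^a=\prod_sQ_s^{a_s}(R)$. We define sets $V_a$ recursively, starting from $V_0=\sh\U$. If $s$ is the last index with $a_s>0$, put
\begin{gather*}
a'=(a_1+1,\dots,a_{s-1}+1,a_s-1,0,\dots,0),\qquad a''=(a_1,\dots,a_{s-1},0,\dots,0),\\
V_a=V_{a''}\cup\{\mathrm M\one_{V_{a'}}\ge\eta_s/2\}.
\end{gather*}
Order the vectors lexicographically, comparing last coordinates first. This is a well-ordering in which $a'$ and $a''$ precede $a$, so the recursion terminates. By the maximal theorem, $|V_a|/|\sh\U|$ is bounded in terms of $a$ and the $\eta_i$ alone.

Let $\epsilon_a=\Prob(R^a\not\subset V_a)$. Then $\epsilon_0=0$, and we claim that
\begin{equation}\label{e.recursion}
\epsilon_a\le\epsilon_{a''}+\frac2{\eta_s}\bigl(\eta_1+\dots+\eta_{s-1}+\epsilon_{a'}\bigr).
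\end{equation}
Let $E$ be the event that $(R')^{a'}\not\subset V_{a'}$, or that $Q_i^{a_i}(R)\not\subset Q_i^{a_i+1}(R')$ for some $i<s$. By \eqref{e.quantile} and the symmetry of $(R,R')$,
\[
\Prob(E)\le\eta_1+\dots+\eta_{s-1}+\epsilon_{a'}.
\]
Outside an event of probability at most $\epsilon_{a''}+2\Prob(E)/\eta_s$, the rectangle $R$ satisfies both $R^{a''}\subset V_{a''}$ and $\Prob(E\mid R)\le\eta_s/2$. Fix such an $R$. We must show that $R^a\subset V_a$.

If $Q_s^{a_s}(R)=R_s$, then $R^a=R^{a''}$ and we are done. Otherwise, with conditional probability at least $\eta_s/2$, the event $E$ fails and $Q_s^{a_s-1}(R')\supset Q_s^{a_s}(R)$. When this happens,
\[
Q_1^{a_1}(R)\times\dots\times Q_s^{a_s}(R)\times\{(z_{s+1},\dots,z_t)\}\subset(R')^{a'}\subset V_{a'} .
\]
The point $(z_{s+1},\dots,z_t)$ is uniformly distributed in $R_{s+1}\times\dots\times R_t$. It follows that $|R^a\cap V_{a'}|\ge\frac12\eta_s|R^a|$, and so $R^a\subset V_a$. This proves \eqref{e.recursion}.

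By induction, \eqref{e.recursion} bounds $\epsilon_a$ by a finite sum of monomials in $\eta_1^{\pm1},\dots,\eta_s^{\pm1}$ that depends only on $a$. In each monomial, the variable of smallest index has index less than $s$ and a positive exponent. Take $a=(1,\dots,1)$, and choose $\eta_t,\eta_{t-1},\dots,\eta_1$ in this order, each sufficiently small. Then $\epsilon_a\le\delta$ and $\sum_s\eta_s\le\delta$. Put $R^*=R^a$ and $V=V_a$. The last assertion of the lemma follows from \eqref{e.quantile} with $j=0$.
\end{proof}

\subsection{The Proof of Theorem~\ref{t.dyadic}}

Apply Lemma~\ref{l.cover} with $\delta=1/12$. The definition of $\lambda$ gives $\Prob(Y(z)<\lambda/4)\le1/4$. Also,
\[
\Prob(R'\not\subset R^*\mid z,R)=1-Y_{R^*}(z)/Y(z),
\]
so $Y_{R^*}(z)<Y(z)/2$ has probability at most $2\delta$. Consequently the event
\[
\mathcal G=\{R^*\subset V,\ Y_{R^*}(z)\ge\lambda/8\}
\]
has probability at least $1/2$. Move its mass to the enlarged rectangles by setting
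\[
\nu_S|S|=\Prob\bigl(\mathcal G\cap\{R^*=S\}\bigr)\int Y .
\]
The sequence $\nu$ has $N$ scales and is carried by rectangles contained in $V$. Moreover $\sum_S\nu_S|S|\ge\frac12\lambda|\sh\U|$. Thus $\norm\nu_{\Car}\gtrsim\lambda$. The case $r=1$, applied to $\nu$, yields a dyadic rectangle $S_0$ with
\begin{align*}
\frac{\lambda|S_0|}{(\log N)^m}\lesssim\sum_{S\subset S_0}\nu_S|S|
&\le\Prob\bigl(R\subset S_0,\ Y_{S_0}(z)\ge\lambda/8\bigr)\int Y\\
&=\int_{\{Y_{S_0}\ge\lambda/8\}}Y_{S_0}
\le(8/\lambda)^{r-1}\int Y_{S_0}^{\,r}.
\end{align*}
This proves the theorem.\qed

\section{The Lower Bound}\label{s.lower}

Call a Fourier multiplier on $\R^d$ \emph{admissible} if its symbol is smooth away from the origin, homogeneous of degree zero, and not constant. Such an operator is a multiple of the identity plus a principal value convolution. Its kernel is smooth away from the origin, homogeneous of degree $-d$, and not identically zero \cite[Ch.~III, Theorem~6]{St}.

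Fix admissible operators $\mathrm T_s$ on $\R^{d_s}$, with kernels $K_s$. Form $\mathrm C(b,\cdot)$ and $\Pi$ as before, with $\mathrm T_s$ in place of $\mathrm R_{s,j_s}$. Writing $\mathrm T_E=\prod_{s\in E}\mathrm T_s$, we have
\[
\Pi(u,v)=\sum_{E\subset\{1,\dots,t\}}(-1)^{\#E}(\mathrm T_{E^c}u)(\mathrm T_E^{\mathrm{tr}}v).
\]
Let $\norm f_\odot$ be the infimum of $\sum_k\norm{u_k}_p\norm{v_k}_{p'}$ over the representations $f=\sum_k\Pi(u_k,v_k)$. Then $\norm f_1\lesssim\norm f_\odot$, and for bounded $b$,
\begin{equation}\label{e.pairing}
\Bigl|\int bf\Bigr|\le\norm{\mathrm C(b,\cdot)}_{p\to p}\norm f_\odot .
\end{equation}

\begin{extended}\label{t.extended}
The lower bound in \eqref{e.main}, the estimate \eqref{e.sharp} and the factorization of $H^1$ functions with $N$ scales all hold for $\mathrm C$ and $\Pi$, with constants depending also on the $\mathrm T_s$. The symbol in \eqref{e.sharp} does not depend on the $\mathrm T_s$.
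\end{extended}

All the remaining proofs are given in this generality.

\begin{proposition}\label{p.rectangle}
If $g$ is a finite combination of wavelets $w_R^\varepsilon$ with $R$ contained in a dyadic rectangle $S$, then
\begin{equation}\label{e.rectangle}
\norm g_\odot\lesssim|S|^{1/q}\norm g_{q'} .
\end{equation}
\end{proposition}

\begin{proof}
Transposing all the $\mathrm T_s$ interchanges the arguments of $\Pi$, up to sign. So we may assume that $p=q$.

We first prove \eqref{e.rectangle} when $S=\prod Q_s$ is any product of cubes, of side lengths $\ell_s$, and $g\in L^{q'}$ is supported in $S$ with $\int g\,dx_s=0$ for every $s$. By homogeneity there is a point $z_s$ such that $z_s+[-2,2]^{d_s}$ contains neither the origin nor a zero of $K_s$. Put $\widetilde S=\prod_s(Q_s-\ell_sz_s)$. Expand smooth cutoffs of the functions $1/K_s$ in Fourier series. For $x\in S$ and $y\in\widetilde S$ we obtain
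\[
\prod_s\frac1{K_s(x_s-y_s)}=|S|\sum_\nu c_\nu e_\nu(x)\overline{e_\nu(y)},\qquad\sum_\nu|c_\nu|\lesssim1,
\]
where $e_\nu(x)=\exp(i\sum_s\nu_s\cdot x_s/\ell_s)$. The rectangles $S$ and $\widetilde S$ are separated in every coordinate. So on $S\times\widetilde S$ the commutator has kernel
\[
\Delta b(x,y)\prod_sK_s(x_s-y_s),\qquad\Delta b(x,y)=\sum_E(-1)^{\#E}b(y_E,x_{E^c}).
\]
By the cancellation of $g$, for every bounded $b$,
\[
\int bg=\frac1{|S|}\int_S\int_{\widetilde S}\Delta b(x,y)g(x)\,dy\,dx=\sum_\nu c_\nu\int\mathrm C(b,\overline{e_\nu}\one_{\widetilde S})\,e_\nu g .
\]
Thus $g=\sum_\nu c_\nu\Pi(\overline{e_\nu}\one_{\widetilde S},e_\nu g)$, which gives \eqref{e.rectangle}.

It remains to handle the tails of the wavelets. In one parameter, let $\mathrm P$ be the projection onto finitely many wavelets whose cubes lie in a dyadic cube $Q$. Let $A_0=2Q$ and $A_i=2^{i+1}Q\setminus2^iQ$ for $i\ge1$, and put
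\[
\mathrm U_ih=\one_{A_i}\mathrm Ph-\frac{\one_Q}{|Q|}\int_{A_i}\mathrm Ph .
\]
Then $\sum_i\mathrm U_i=\mathrm P$, and $\mathrm U_ih$ is supported in $2^{i+1}Q$ and has integral zero. For $i\ge1$ and any $J$, Schur's test shows that the wavelets of side $2^{-j}\ell(Q)$ contribute $O(2^{-J(i+j)})$ to the $L^{q'}$ operator norm of $\one_{A_i}\mathrm P$. Since $\mathrm P$ is uniformly bounded, $\norm{\mathrm U_i}_{q'\to q'}\lesssim2^{-Ji}$ for all $i\geq0$ and any $J$.

Now write $g=\sum_{i_1,\dots,i_t}(\mathrm U_{i_1}\otimes\dots\otimes\mathrm U_{i_t})g$. Apply the first part of the proof to each term, with the rectangle $\prod_s2^{i_s+1}S_s$, and sum.
\end{proof}

\begin{proof}[Proof of the factorization and of the lower bound]
Suppose first that $f$ lies in the span $X$ of the wavelets indexed by a finite family $\U$ with $N$ scales. By Proposition~\ref{p.rectangle}, $\norm\cdot_\odot$ is a finite norm on $X$. The Hahn--Banach theorem gives $b\in X$ with
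\[
\int bf=\norm f_\odot,\qquad\Bigl|\int bg\Bigr|\le\norm g_\odot\quad(g\in X).
\]
Let $S$ be a dyadic rectangle, and let $\mathrm P_S$ project onto the wavelets with $R\in\U$ and $R\subset S$. For $h\in L^{q'}$,
\[
\Bigl|\int(\mathrm P_Sb)\,h\Bigr|\le\norm{\mathrm P_Sh}_\odot\lesssim|S|^{1/q}\norm h_{q'} .
\]
So the sequence $\mu(b)$ satisfies $\int Y_S^{q/2}\simeq\norm{\mathrm P_Sb}_q^q\lesssim|S|$. Theorem~\ref{t.dyadic}, with $r=q/2$, gives $\norm b_{\BMO}\lesssim(\log N)^{m/q}$. Hence
\begin{equation}\label{e.factor}
\norm f_\odot\lesssim(\log N)^{m/q}\norm f_{H^1}.
\end{equation}
A general $f\in H^1$ with $N$ scales is a sum of finite blocks $f_i$ of its wavelet expansion with $\sum_i\norm{f_i}_{H^1}\lesssim\norm f_{H^1}$. So \eqref{e.factor} holds for it too.

Now let $b$ be a Schwartz symbol with $N$ scales, and take $f$ from \eqref{e.norming}. This $f$ has $N$ scales, and by \eqref{e.pairing},
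\begin{equation}\label{e.chain}
\norm b_{\BMO}\norm f_{H^1}\lesssim\norm{\mathrm C(b,\cdot)}_{p\to p}\norm f_\odot .
\end{equation}
Together with \eqref{e.factor}, this is the lower bound in \eqref{e.main}.
\end{proof}

Inequality \eqref{e.chain} remains true with the maximum over $\vec\jmath$ and the norm of $L^p\widehat\odot L^{p'}$. Therefore \eqref{e.sharp} implies the optimality claimed in the Weak Factorization Theorem. The last assertion of that theorem then follows from the open mapping theorem.

\section{The Sharpness of the Lower Bound}\label{s.sharp}

It remains to prove \eqref{e.sharp}. We work on $\R\times\R$ until \S\ref{ss.higher}, and write $(\xi,\eta)$ for the frequency variables. The integer $n$ is large, and implied constants do not depend on it.

\subsection{The Symbol}

There is a trigonometric polynomial $0\le\varphi\le1$ such that $\omega=\varphi^2$ has degree $D\lesssim n^2$ and
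\[
\mean\omega=\tfrac12,\qquad\mean\omega^2\ge\tfrac12\bigl(1-\tfrac1n\bigr).
\]
Indeed, let $\varphi$ be a Fej\'er mean of order $Cn^2$ of the indicator of an arc $J$. Choose the length of $J$, by continuity, so that $\mean\omega=1/2$. The second condition follows for large $C$ from $\omega-\omega^2\le2|\varphi-\one_J|$. Put $L=4^n$ and $\sigma=3D/L$. For large $n$ we have $2^n\sigma\le1$ and $\sigma<2^{-7}$.

Consider the tree of binary words $v$ of length at most $n$. Write $u\prec v$ if $u$ is a proper prefix of $v$. The letter $k$ will denote a leaf, that is, a word of length $n$. List the vertices in two ways. In the first list, $v$ is followed by the subtree of $v0$ and then by that of $v1$. In the second list these two subtrees are interchanged. If $v$ has positions $i,j\ge1$ in the two lists and its subtree has $\tau$ vertices, put
\[
\alpha_v=L^i,\quad\alpha_v^+=L^{i+\tau},\qquad\beta_v=L^j,\quad\beta_v^+=L^{j+\tau}.
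\]
For a vertex that is not a leaf,
\[
\alpha_v<\alpha_{v0}<\alpha_{v0}^+=\alpha_{v1}<\alpha_{v1}^+=\alpha_v^+,\qquad
\beta_v<\beta_{v1}<\beta_{v1}^+=\beta_{v0}<\beta_{v0}^+=\beta_v^+ .
\]
In particular, the two lists order the leaves oppositely. Define
\begin{gather*}
\omega_v(x,y)=\omega(\alpha_vx-\beta_vy),\qquad W_v=\prod_{u\prec v}\omega_u,\\
b_k^0(x,y)=e^{i(\alpha_kx+\beta_ky)}\prod_{u\prec k}\varphi(\alpha_ux-\beta_uy),\qquad b^0=\sum_kb_k^0 .
\end{gather*}
Then $|b_k^0|^2=W_k\le1$, and the spectrum of $W_v$ lies in $\{|\xi|\le\sigma\alpha_v,\ |\eta|\le\sigma\beta_v\}$.

\begin{lemma}\label{l.moments}
We have $\mean|b^0|^2=1$ and $\mean|b^0|^4\ge n/4$.
\end{lemma}

\begin{proof}
A relation $\sum r_v\alpha_v=0$ with integers $|r_v|\le2D$ forces all $r_v=0$. So the mean of a product of factors $\omega_v$ or $\omega_v^2$, over distinct vertices, is the product of their means. The $b_k^0$ have disjoint spectra, whence $\mean|b^0|^2=\sum_k\mean W_k=1$.

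On the spectrum of $b_k^0b_{k'}^0$, both $\xi/\max\{\alpha_k,\alpha_{k'}\}$ and $\eta/\max\{\beta_k,\beta_{k'}\}$ lie in $[1/2,3]$. The two maxima determine the unordered pair $\{k,k'\}$. Hence $\mean|b^0|^4\ge\sum_{k\ne k'}\mean(W_kW_{k'})$.

There are $2^{i+1}4^{n-1-i}$ ordered pairs whose longest common prefix has length $i<n$. Each contributes $(\mean\omega^2)^{i+1}4^{-(n-1-i)}$. The total is at least $\sum_{i<n}(1-1/n)^{i+1}\ge n/4$.
\end{proof}

\subsection{The Holomorphic Embedding}

Let $\Hol^r$ be the space of functions in $L^r(\R^2)$ with spectrum in $[0,\infty)^2$. We identify such a function $g$ with its holomorphic extension, and write
\[
g_k(x,y)=g(x+i/\alpha_k,\,y+i/\beta_k).
\]
The next lemma is a version of the embeddings in \cite[\S2.3]{LPR} and \cite[Proposition~14.1]{DPV2}. The weighted induction used to prove it is close to \cite[\S2.8]{MLZ}.

\begin{lemma}\label{l.embed}
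For $g\in\Hol^2$ and $h_1,h_2\in[1/2,3/2]$,
\[
\sum_k\int W_k(x,y)\,|g(x+ih_1/\alpha_k,\,y+ih_2/\beta_k)|^2\,dx\,dy\lesssim\norm g_2^2 .
\]
\end{lemma}

\begin{proof}
The three sets $\Gamma_\vartheta=\bigcup_{i\ge1}[\vartheta L^i,2\vartheta L^i]$, $\vartheta\in\{2^{-3},2^{-5},2^{-7}\}$, are disjoint. So each point $(\xi,\eta)$ has both coordinates outside one of them. After splitting $g$ into three orthogonal parts, we may fix $\vartheta$ and assume that $\widehat g$ vanishes whenever $\xi$ or $\eta$ is in $\Gamma_\vartheta$.

Write $g[I,J]$ for the part of $g$ with spectrum in $I\times J$. For a vertex $v$, cut $[0,\vartheta\alpha_v^+)$ at $\vartheta\alpha_v$, and cut $[0,\vartheta\beta_v^+)$ at $\vartheta\beta_v$. Denote the four resulting parts of $g$ by $g_v^{00},g_v^{10},g_v^{01},g_v^{11}$. The first superscript refers to $\xi$, and $0$ indicates the lower interval.

The multiplier $e^{-h_1\xi/\alpha_k-h_2\eta/\beta_k}$ differs from the multiplier defining $g_k^{00}$ by at most a constant times
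\[
\min\{\xi/\alpha_k,\alpha_k/\xi\}+\min\{\eta/\beta_k,\beta_k/\eta\}.
\]
The squares of these quantities have a bounded sum over $k$, and $W_k\le1$. It therefore suffices to prove, for $v$ the root, that
\begin{equation}\label{e.induct}
\sum_{k\succeq v}\int W_k|g_k^{00}|^2\le\int W_v\bigl(|g_v^{00}|^2+3|g_v^{10}|^2+3|g_v^{01}|^2+12|g_v^{11}|^2\bigr).
\end{equation}
We prove this for all $v$ by induction. It is trivial at a leaf.

Suppose that it holds at $v0$ and $v1$. Cut $[0,\vartheta\alpha_v^+)$ at $\vartheta\alpha_v,\vartheta\alpha_{v0},\vartheta\alpha_{v1}$ into $I_0,\dots,I_3$. Cut $[0,\vartheta\beta_v^+)$ at $\vartheta\beta_v,\vartheta\beta_{v1},\vartheta\beta_{v0}$ into $J_0,\dots,J_3$. Abbreviate $I_{01}=I_0\cup I_1$, and so on.

The spectrum of $g$ has a gap above each cut, and $\sigma<\vartheta$. So the sixteen functions $g[I_i,J_j]$ are orthogonal with respect to the weight $W_v$. Likewise, the nine blocks with rows $I_{01},I_2,I_3$ and columns $J_{01},J_2,J_3$ are orthogonal with respect to $W_v\omega_v=W_{v0}=W_{v1}$. The inequalities at $v0$ and $v1$ give these nine blocks the coefficients
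\[
\begin{pmatrix}1&1&3\\3&3&12\\0&0&0\end{pmatrix}+\begin{pmatrix}1&3&0\\1&3&0\\3&12&0\end{pmatrix}=\begin{pmatrix}2&4&3\\4&6&12\\3&12&0\end{pmatrix}.
\]
The left side of \eqref{e.induct} is thus at most
\[
\int W_v\omega_v\Bigl(2|g[I_{01},J_{01}]|^2+4|g[I_{23},J_{01}]|^2+4|g[I_{01},J_{23}]|^2+12|g[I_{23},J_{23}]|^2\Bigr).
\]

In the fourth term we use $\omega_v\le1$. In the second, we use
\[
4|g[I_{23},J_{01}]|^2\le6|g[I_{23},J_0]|^2+12|g[I_{23},J_1]|^2 .
\]
The function $W_v|g[I_{23},J_0]|^2$ has spectrum in $|\eta|<\beta_v$. Against it, $\omega_v$ may be replaced by its mean $1/2$. The second term is therefore at most
\[
\int W_v\bigl(3|g[I_{23},J_0]|^2+12|g[I_{23},J_1]|^2\bigr).
\]
The third term is symmetric.

For the first term, write $g[I_{01},J_{01}]=g_v^{00}+h$. A nonconstant term of $\omega_v$ translates the spectrum of $W_vg_v^{00}$ by a nonzero integer multiple of $(\alpha_v,-\beta_v)$. This moves it out of $[0,\infty)^2$. Hence
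\[
\int W_v\omega_vg_v^{00}\,\overline h=\tfrac12\int W_vg_v^{00}\,\overline h=0,\qquad\int W_v\omega_v|g_v^{00}|^2=\tfrac12\int W_v|g_v^{00}|^2 .
\]
So the first term is at most $\int W_v(|g_v^{00}|^2+2|h|^2)$. Adding the four estimates, and using the orthogonality of the sixteen blocks, we get \eqref{e.induct}.
\end{proof}

\begin{proposition}\label{p.embed}
For $1<r<\infty$ and $g\in\Hol^r$,
\[
\Bigl\lVert\Bigl(\sum_kW_k|g_k|^2\Bigr)^{1/2}\Bigr\rVert_r\lesssim n^{|1/2-1/r|}\norm g_r .
\]
\end{proposition}

\begin{proof}
For a dyadic rectangle $R$ with sides $1/\alpha_k$ and $1/\beta_k$, put $\mu_R=\sup_RW_k$ and $g_R=\sup_R|g_k|$. For all other rectangles put $\mu_R=g_R=0$. Then
\[
\sum_kW_k|g_k|^2\le F:=\sum_R\mu_Rg_R^2\one_R .
\]
Bernstein's inequality gives $\mu_R\le W_k+4\sigma$ on $3R$. By the sub-mean value property,
\[
|R|g_R^2\lesssim\int_{[1/2,3/2]^2}\int_{3R}|g(x+ih_1/\alpha_k,\,y+ih_2/\beta_k)|^2\,dx\,dy\,dh .
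\]
Since $2^n\sigma\le1$, Lemma~\ref{l.embed} implies
\begin{equation}\label{e.discrete}
\sum_R\mu_R|R|g_R^2\lesssim\norm g_2^2\qquad(g\in\Hol^2).
\end{equation}

Let $S=I\times J$ have center $(c_I,c_J)$. Test \eqref{e.discrete} on
\[
g(x,y)=\Bigl(\frac{x-c_I}{|I|}+i\Bigr)^{-1}\Bigl(\frac{y-c_J}{|J|}+i\Bigr)^{-1}.
\]
This shows that $\norm\mu_{\rec}\lesssim1$. As $\mu$ has $2^n$ scales, Theorem~\ref{t.dyadic} gives $\norm\mu_{\Car}\lesssim n$.

Let $\mathrm P_+$ be the Fourier projection onto $[0,\infty)^2$. We must bound on $L^r$ the $\ell^2$-valued linear map $\Lambda f=(W_k^{1/2}(\mathrm P_+f)_k)_k$. The case $r=2$ is \eqref{e.discrete}. For an integer $\kappa\ge2$, apply \eqref{e.discrete} to $g^\kappa$, as in \cite[\S3.5]{LPR}. With \eqref{e.car2}, this gives
\[
\int F^\kappa\lesssim n^{\kappa-1}\sum_R\mu_R|R|g_R^{2\kappa}\lesssim n^{\kappa-1}\norm g_{2\kappa}^{2\kappa}.
\]
This is the assertion for $r=2\kappa$. The Riesz--Thorin theorem gives it for all $r\ge2$.

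For $g\in\Hol^1$ let $g^*=\sup_Rg_R\one_R$. By subharmonicity, $(g^*)^{1/2}$ is dominated by the iterated Hardy--Littlewood maximal function of $|g|^{1/2}$. So $\norm{g^*}_1\lesssim\norm g_1$. Since $F\le g^*\sum_R\mu_Rg_R\one_R$, \eqref{e.car1} yields
\[
\int F^{1/2}\le\norm{g^*}_1^{1/2}\Bigl(\sum_R\mu_R|R|g_R\Bigr)^{1/2}\lesssim n^{1/2}\norm g_1 .
\]
The projection $\mathrm P_+$ maps $H^1$ boundedly into $\Hol^1$. Thus $\Lambda$ maps $H^1$ to $L^1(\ell^2)$ with norm $O(n^{1/2})$.

For $1<r<2$, Lemma~\ref{l.CZ} with $\tau=\gamma n^{1/2}$ gives
\[
|\{|\Lambda f|>\gamma\}|\lesssim\bigl(\gamma^{-2}\tau^{2-r}+n^{1/2}\gamma^{-1}\tau^{1-r}\bigr)\norm f_r^r=2\gamma^{-r}n^{1-r/2}\norm f_r^r .
\]
So the weak type $(r,r)$ norm is $O(n^{1/r-1/2})$. Marcinkiewicz interpolation between two such exponents finishes the proof.
\end{proof}

\subsection{The Commutator in the Plane}

Let $\mathrm H_1,\mathrm H_2$ be the Hilbert transforms in $x$ and $y$.

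\begin{proposition}\label{p.plane}
Let $|\chi|\le1$ have spectrum in $[-1,1]^2$, and put $b=\chi b^0$. Then
\[
\norm{[[\mathrm M_b,\mathrm H_1],\mathrm H_2]}_{p\to p}\lesssim n^{1/2-1/q}.
\]
\end{proposition}

\begin{proof}
The spectrum of $b$ lies in the positive quadrant. So the commutator equals $-4\mathrm P_+\mathrm M_b\mathrm P_-$, where $\mathrm P_-$ projects onto the negative quadrant. It suffices to estimate $\int\overline b\,fg$ for unit vectors $f\in\Hol^p$ and $g\in\Hol^{p'}$.

Let $\partial_k=\alpha_k^{-1}\partial_x$ and $\partial_k'=\beta_k^{-1}\partial_y$. On $\Hol^1$, the map $u\mapsto-e^2\partial_k\partial_k'u_k$ has the multiplier $\psi(\xi/\alpha_k,\eta/\beta_k)$, where $\psi(\xi,\eta)=\xi\eta e^{2-\xi-\eta}$. Note that $\psi(1,1)=1$.

The spectrum of $\chi b_k^0$ lies in the box $|\xi/\alpha_k-1|,|\eta/\beta_k-1|\le\sigma$. Multiply $1-\psi(\xi/\alpha_k,\eta/\beta_k)$ by a smooth cutoff adapted to this box. The result is a multiplier whose kernel has $L^1$ norm $O(\sigma)$. Therefore
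\[
\int\overline{\chi b_k^0}\,fg=-e^2\int\overline{\chi b_k^0}\;\partial_k\partial_k'(f_kg_k)+O(\sigma).
\]
Sum over the $2^n$ leaves, and use $|\chi b_k^0|\le W_k^{1/2}\le1$. We obtain
\begin{align*}
\Bigl|\int\overline b\,fg\Bigr|\lesssim1&+\int\sum_kW_k^{1/2}\bigl(|\partial_k\partial_k'f_k||g_k|+|f_k||\partial_k\partial_k'g_k|\bigr)\\
&+\int\sum_k\bigl(|\partial_kf_k||\partial_k'g_k|+|\partial_k'f_k||\partial_kg_k|\bigr).
\end{align*}

The $\alpha_k$ are distinct powers of two. By the Littlewood--Paley inequality in $x$, the sequence $\partial_kf(x+i/\alpha_k,y)$ is bounded in $L^p(\ell^2)$. Passing from it to $\partial_kf_k$ or $\partial_k\partial_k'f_k$ applies an operator in $y$ that is dominated by the Hardy--Littlewood maximal function. By the Fefferman--Stein inequality, these two sequences are also bounded in $L^p(\ell^2)$. The same holds for $\partial_k'f_k$ by symmetry, and for $g$ with the exponent $p'$.

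So the second integral is $O(1)$. By Proposition~\ref{p.embed} with $r=p$ and $r=p'$, the first is $O(n^{1/2-1/q})$.
\end{proof}

\subsection{Higher Dimensions and More Parameters}\label{ss.higher}

On $\R^{d_s}$ fix a nonzero Schwartz function $\Phi_s$ with $|\Phi_s|\le1$ and spectrum in the unit ball. Put $\rho=2^n$. For $X\in\R^{d_1}$ and $X'\in\R^{d_2}$, with first coordinates $X_1$ and $X_1'$, define
\[
B(X,X')=\Phi_1(X/\rho)\,\Phi_2(X'/\rho)\,b^0(X_1,X_1').
\]
This is a Schwartz function. Its spectrum lies in the set $1\le|\xi_s|\le2^{n2^{n+2}}$, $s=1,2$. We claim that
\begin{equation}\label{e.pair}
\norm{[[\mathrm M_B,\mathrm T_1],\mathrm T_2]}_{p\to p}\lesssim n^{1/2-1/q},\qquad\norm B_4^4\gtrsim n\norm B_2^2 .
\end{equation}

The function $|b^0|^4$ has integer frequencies, while $|\Phi_s(\cdot/\rho)|^4$ has spectrum in the ball of radius $4/\rho<1$. Hence $\norm B_4^4$ is $\mean|b^0|^4$ times the integral of the fourth power of the modulus of the envelope. The same reasoning applies to $\norm B_2^2$. So the second inequality follows from Lemma~\ref{l.moments}.

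For the first, suppose that the $\mathrm T_s$ have odd symbols. By the method of rotations, each is an integral, against a bounded density on the sphere, of the directional Hilbert transforms $\mathrm H_\theta$. The operator $[[\mathrm M_B,\mathrm H_\theta],\mathrm H_{\theta'}]$ acts on each plane parallel to $(\theta,0)$ and $(0,\theta')$ as the double Hilbert commutator of the restriction of $B$.

If $|\theta_1|,|\theta_1'|\ge1/\rho$, use $x=X_1$ and $y=X_1'$ as coordinates on the plane. This changes the Hilbert transforms at most by a sign. The restriction of $B$ becomes $\chi b^0$, with $\chi$ as in Proposition~\ref{p.plane}. By Fubini's theorem, the norm is $O(n^{1/2-1/q})$. The other pairs of directions have measure $O(1/\rho)$, and for them the norm is $O(\norm B_\infty)=O(2^n)$. This proves the odd case, which includes the Riesz transforms.

An even multiplier $\mathrm T$ equals $-\sum_j\mathrm R_j(\mathrm R_j\mathrm T)$, a sum of products of two odd ones. The identity $[\mathrm M_B,\mathrm{AA}']=[\mathrm M_B,\mathrm A]\mathrm A'+\mathrm A[\mathrm M_B,\mathrm A']$ therefore reduces the general case to the odd one. This proves \eqref{e.pair}.

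\begin{proof}[Proof of \eqref{e.sharp}]
For large $N$ take $n=\lfloor\frac12\log_2N\rfloor$, so that $n2^{n+2}\le N$. Let $b$ be the tensor product of $m$ functions $B$ as above, one for each pair of factors $\R^{d_{2i-1}}\times\R^{d_{2i}}$. If $t$ is odd, multiply also by a fixed nonzero Schwartz function of $x_t$ with spectrum in $1\le|\xi_t|\le2$. Then $b$ has spectrum in \eqref{e.band}.

The commutator of $b$ is the tensor product of the commutators of its factors. By \eqref{e.pair} and \eqref{e.L4},
\[
\norm{\mathrm C(b,\cdot)}_{p\to p}\lesssim n^{m/2-m/q},\qquad\norm b_{\BMO}^2\gtrsim\frac{\norm b_4^4}{\norm b_2^2}\gtrsim n^m .
\]
Since $n\simeq\log N$, this is \eqref{e.sharp}. The proofs of the Main Theorem, of its extension and of the Weak Factorization Theorem are complete.
\end{proof}

\end{document}
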